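# Weakly harmonic maps with a nonintegrable Hessian: counterexamples and optimal summability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider weakly harmonic maps, that is $H^1$ solutions of
$$-\Delta u=A(u)(Du,Du)\quad\text{in }\Omega,\qquad u(x)\in N,$$
where $\Omega\subset\mathbb R^n$, $n\ge3$, and $N$ is a closed Riemannian manifold. When $N$ is a round sphere or a homogeneous space, every solution belongs to $W^{2,1}_{\rm loc}$. T. Rivière conjectured that a $W^{2,1}$ estimate holds for every target.

We disprove this conjecture in every dimension $n\geq 3$. We construct solutions of arbitrarily small energy whose Hessian is not integrable near any point of a set of almost full measure. The target can be real analytic and arbitrarily close to a homogeneous space. It can also be a hypersurface of $\mathbb R^5$, or any closed manifold of dimension at least three with a metric taken from a nonempty $C^1$ open set.

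We also determine the exact summability. For $\Phi$ nondecreasing, $\Phi(|D^2u|)$ is locally integrable for all weakly harmonic maps into these targets if and only if $\int_1^\infty\Phi(t)t^{-2}dt<\infty$.

**Keywords:** weakly harmonic maps, $W^{2,1}$ estimate, Hardy space, conservation laws, many small holes.

**MSC:** 58E20, 35J47, 35B65, 35B27.

## 1 Introduction

This paper concerns the second derivatives of the solutions $u\in H^1(\Omega;N)$ of
$$-\Delta u=A(u)(Du,Du)\quad\text{in }\mathcal D'(\Omega). \tag{1.1}$$
Here $\Omega$ is a bounded open set of $\mathbb R^n$, $N$ is a closed submanifold of $\mathbb R^L$, and $A$ is its second fundamental form. The right-hand side of (1.1) belongs to $L^1$, which by itself only places $D^2u$ in weak $L^1$. The question is whether the structure of the equation improves this to
$$u\in W^{2,1}_{\rm loc}(\Omega). \tag{1.2}$$

For round spheres and homogeneous targets the answer is positive in every dimension. Indeed F. Hélein [10] wrote the right-hand side as a sum of div-curl products, and these belong to the Hardy space $\mathcal H^1_{\rm loc}$ by [7]. In particular, the everywhere discontinuous maps into $S^2$ constructed in [15] satisfy (1.2). The corresponding estimate is a main tool in the energy quantization theorem of [13].

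In [16] T. Rivière asks three questions for a general target: whether (1.2) holds, whether the nonlinearity lies in $\mathcal H^1_{\rm loc}$, and whether (1.1) can be put in divergence form. For $n=2$ he constructs local conservation laws, and he leaves their existence in higher dimension as an open problem. He also states the following conjecture (we quote it from Section 1 of the arXiv version).

> For every $n$, every closed $N$ and every $C>0$, there is $\delta>0$ such that every solution $u\in H^1(B_2;N)$ of (1.1) with $\int_{B_2}|Du|^2\le\delta$ satisfies $\int_{B_1}|D^2u|\le C$.

In [12] T. Lamm and B. Sharp obtain the $W^{2,1}$ bound for $n=2$, for large energies as well. In [2] C. Bellettini and G. Tian obtain it for a class of triholomorphic maps. As far as we know, no weakly harmonic map violating (1.2) appears in the literature.

In the present paper we prove that the conjecture is false for every $n\ge3$, and that even the qualitative property (1.2) fails. In fact no integral condition on $|D^2u|$ holds beyond those which follow from $\Delta u\in L^1$ (Theorem 4.1). The Hardy space property fails too, and so does the local existence of the conservation laws of [16] (Corollary 4.2). This happens for open sets of targets, and for arbitrarily small analytic deformations of a homogeneous space (Theorem 4.3).

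Our method comes from the paper [9] by D. Giachetti, P. J. Martínez-Aparicio and F. Murat. These authors study nonnegative solutions of scalar equations such as $-\Delta s=F\ge0$, with $F$ singular at $s=0$, in domains with many small holes of the critical size of [6]. They use the test function $\varphi Z_\delta(s)$, where $Z_\delta$ is a nonincreasing cut-off of the interval $[0,\delta]$. The term containing $Z_\delta'$ has a favourable sign, so that
$$\int_{\{s\le\delta\}}F\varphi\le\int Z_\delta(s)\,Ds\cdot D\varphi .$$
The right-hand side tends to zero with $\delta$, because $Ds=0$ a.e. on $\{s=0\}$. No positivity of $s$ is required.

We apply this computation to $s=\psi(u)$, where $K=\{\psi\ge0\}$ is a part of $N$ with strictly convex boundary and $u$ solves a minimization problem constrained to $K$. It gives two things. First, the constraint exerts no force, so that $u$ solves (1.1). Second, a truncation $z$ of $s$ is superharmonic, and $-\Delta z$ dominates the energy density of $u$ near $\partial K$.

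We then force $u$ to move inside many small balls, which play the role of the holes. A hole of radius $a$ costs an energy of order $a$ and gives $-\Delta z$ a mass of order $a$. At distance $r$ from the hole, this mass creates a Hessian of size $a/r^3$, whose integral diverges logarithmically.

To force the motion we add to the energy a term which is invariant under variations in the target. This way of producing nonminimizing weakly harmonic maps is due to F. Bethuel, H. Brezis and J.-M. Coron [3], and we use the dipoles of [4]. We need a functional which is coercive although the constant map does not minimize it. We obtain one by placing three dipoles on the sides of a triangle. Nonconstant weakly harmonic maps into $S^2$ with constant trace were recently found by D. Ziener [17], who minimizes in a symmetric class with prescribed singularities. His maps satisfy (1.2), since their target is round.

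The paper is organized as follows. Section 2 contains the assumptions on the target. Section 3 defines the solutions and their Hessians, and Section 4 states the results. In Section 5 we solve the variational problem with holes, and in Section 6 we prove the estimates near a hole. Section 7 contains the proofs of Theorem 4.1 and Corollary 4.2. The targets are constructed in Section 8.

## 2 Assumptions

Let $N$ be a smooth compact Riemannian manifold without boundary, isometrically embedded in $\mathbb R^L$. We make two assumptions on $N$, which are verified for several families of targets in Section 8.

We first assume that there are $\psi\in C^\infty(N)$ and $y_0\in N$ such that
$$\psi(y_0)=0,\qquad \nabla\psi\ne0\ \text{ and }\ \nabla^2\psi\text{ is negative definite at every point of }\{\psi=0\}. \tag{2.1}$$
We set $K=\{\psi\ge0\}$. By compactness there are $\delta_0>0$ and $c>0$ such that
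$$-\nabla^2\psi(y)(X,X)\ge c|X|^2\quad\text{if }0\le\psi(y)\le2\delta_0,\ X\in T_yN. \tag{2.2}$$

Secondly, we assume that there exist

- smooth closed $2$-forms $\omega_1,\omega_2,\omega_3$ and a smooth $1$-form $\alpha$ on a neighbourhood of $K$,
- Lipschitz functions $\xi_1,\xi_2,\xi_3$ and a smooth $1$-form $\beta$ on $\mathbb R^3$, with compact supports in $B_1$,
- a number $\theta\in(0,1)$, and a map $U\in H^1_{\rm loc}(\mathbb R^3;K)$ equal to $y_0$ outside $B_1$,

such that
$$
\begin{cases}
i)\ \ \omega_1+\omega_2+\omega_3=d\alpha,\\[2pt]
ii)\ \ \Big|\sum_i(d\xi_i+\beta)(x)\wedge\ell^*\omega_i(y)\Big|\le\theta|\ell|^2\\
\qquad\text{for a.e. }x,\text{ all }y\in K\text{ and all linear }\ell:\mathbb R^3\to T_yN,\\[2pt]
iii)\ \ c_0:=\sum_i\int_{\mathbb R^3}d\xi_i\wedge U^*\omega_i-\int_{\mathbb R^3}|DU|^2>0.
\end{cases}\tag{2.3}
$$
Here $|\ell|$ is the Hilbert–Schmidt norm.

**Remark 2.1.** The ball $B_1$ may be replaced by any ball $B_R$, since one can pass to $R^{-1}\xi_i(R\,\cdot)$, $R^{-1}(R\,\cdot)^*\beta$ and $U(R\,\cdot)$. Assumption (2.3) is preserved when the metric is multiplied by a constant: multiply $\omega_i$ and $\alpha$ by the same constant. It is also preserved by $C^0$ small changes of the metric. Assumption (2.1) is preserved by $C^1$ small changes. ∎

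**Remark 2.2.** In (2.1) it is enough that $\nabla^2\psi$ be negative definite on the tangent spaces of $\{\psi=0\}$. Indeed $1-e^{-\mu\psi}$ defines the same set $K$. Its Hessian on $\{\psi=0\}$ is $\mu(\nabla^2\psi-\mu\,d\psi\otimes d\psi)$, which is negative definite for large $\mu$. ∎

**Notation**

We write $B(b,r)$ for an open ball, $B_r=B(0,r)$, and $|E|$ for the Lebesgue measure of $E$. The orthogonal projection onto $T_yN$ is $P(y)$.

In Sections 5 to 7, the constants $c$ and $C$ are positive and depend only on $N$ and on the data in (2.1) and (2.3). In particular they never depend on the holes.

We fix a smooth nonincreasing function $Z$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and we set
$$Z_\delta(s)=Z(s/\delta),\qquad Y(s)=\int_0^sZ_{\delta_0}(t)\,dt .$$

## 3 Definition of a solution and of its Hessian

**Definition 3.1.** A map $u\in H^1(\Omega;N)$ is *weakly harmonic* if
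$$\int_\Omega Du\cdot D\big(P(u)\phi\big)=0\qquad\forall\phi\in C_c^\infty(\Omega;\mathbb R^L). \tag{3.1}$$

It is classical (see [10]) that (3.1) is equivalent to (1.1). It is also equivalent to $\int Du\cdot DV=0$ for all compactly supported $V\in H^1\cap L^\infty$ with $V(x)\in T_{u(x)}N$ a.e.

The distributional Hessian of our maps will not be a measure, so we work with the pointwise one. Let $\Gamma$ be the fundamental solution of $-\Delta$ in $\mathbb R^n$. We use the following form of the Calderón–Zygmund theorem (see [5] and [1]).

*If $f\in L^1(\mathbb R^n)$ has compact support, then $D(\Gamma*f)$ is approximately differentiable a.e., and its approximate derivative $\mathcal Tf$ satisfies*
$$|\{|\mathcal Tf|>t\}|\le C(n)\,t^{-1}\|f\|_{L^1}\qquad\forall t>0. \tag{3.2}$$

The operator $\mathcal T$ is linear, and $\mathcal Tf=D^2\Gamma*f$ outside the support of $f$.

**Definition 3.2.** Let $\Delta v\in L^1(\Omega)$. Then $v$ is the sum of a Newtonian potential and a harmonic function, so $Dv$ is approximately differentiable a.e. We denote its approximate derivative by $D^2v$.

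If $Dv\in BV(V)$ for an open set $V$, then $D^2v$ is the density of the absolutely continuous part of the distributional Hessian. In that case $D^2v\in L^1(V)$.

## 4 Statements of the results

**Theorem 4.1 (Optimal summability of the Hessian).** *Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a bounded open set, and let $\Phi:[0,\infty)\to[0,\infty)$ be nondecreasing.*

*i) If $\int_1^\infty\Phi(t)t^{-2}dt<\infty$, then $\Phi(|D^2u|)\in L^1_{\rm loc}(\Omega)$ for every weakly harmonic map into any closed manifold.*

*ii) Assume that $N$ satisfies (2.1) and (2.3), and that*
$$\int_1^\infty\frac{\Phi(t)}{t^2}\,dt=\infty. \tag{4.1}$$
*Then for every $\eta>0$ there exist a weakly harmonic map $u\in H^1(\Omega;N)$ and a relatively closed set $S\subset\Omega$ such that*
$$\int_\Omega|Du|^2\le\eta,\qquad|\Omega\setminus S|\le\eta,$$
$$\int_V\Phi(|D^2u|)=\infty\quad\text{for every open set }V\subset\Omega\text{ which meets }S. \tag{4.2}$$

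Part i) is a direct consequence of (3.2). It is stated to show that part ii) is optimal. Condition (4.1) holds for $\Phi(t)=t$, and also for $\Phi(t)=t/\log(e+t)$.

We say that $f\in\mathcal H^1_{\rm loc}(V)$ if, near each point of $V$, $f$ coincides with an element of the Hardy space $\mathcal H^1(\mathbb R^n)$.

**Corollary 4.2 (Absence of compensation).** *Let $u$ and $S$ be given by Theorem 4.1 ii) with $\Phi(t)=t$, and let $V\subset\Omega$ be an open set which meets $S$. Then:*

*i) $Du\notin BV_{\rm loc}(V)$, and in particular $u\notin W^{2,1}_{\rm loc}(V)$.*

*ii) $A(u)(Du,Du)\notin\mathcal H^1_{\rm loc}(V)$.*

*iii) Let $\Theta\in L^2(V;\mathbb R^{L\times L}\otimes\mathbb R^n)$ satisfy $-\Delta u=\Theta\cdot Du$. There is no matrix field $\mathsf A\in H^1(V)\cap L^\infty(V)$ with $\mathsf A^{-1}\in L^\infty(V)$ and $\operatorname{div}(D\mathsf A-\mathsf A\Theta)=0$.*

**Theorem 4.3 (Targets).** *Assumptions (2.1) and (2.3) hold in each of the following cases.*

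*i) $N$ is any closed manifold of dimension at least $3$, and its metric belongs to a certain nonempty set of smooth metrics which is open in the $C^1$ topology.*

*ii) $N$ is a suitable smooth closed hypersurface of $\mathbb R^{k+1}$, for any given $k\ge4$. It can be chosen in any neighbourhood of the unit sphere.*

*iii) $N=S^1\times X$ with the real analytic metric*
$$d\vartheta^2+(1-\kappa\cos\vartheta)\,g_X,$$
*where $(X,g_X)$ is the homogeneous $7$-manifold defined in Section 8 and $\kappa>0$ is any sufficiently small number.*

**Remark 4.4.** Taking $\Omega=B_2$, $\Phi(t)=t$ and $\eta$ small disproves the conjecture quoted in the Introduction. For $\kappa=0$, the target in Theorem 4.3 iii) is homogeneous and (1.2) holds. Property (1.2) is therefore unstable under analytic deformations of the target.

The matrix $\mathsf A$ in Corollary 4.2 iii) is the one which produces the conservation laws of [16]. The antisymmetric potential used there satisfies $|\Theta|\le C|Du|$, so it is arbitrarily small in $L^2$ in our examples. ∎

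**Remark 4.5.** We treat the conjecture as it is stated in [16], namely for all $H^1$ solutions. Our results say nothing about its restriction to stationary harmonic maps, nor about two-dimensional targets. ∎

## 5 A variational problem in a cube with many small holes

In this Section and in the next one, $Q=(0,1)^3$ and $N$ satisfies (2.1) and (2.3).

### 5.1 The functional

For $y\in K$ and $\ell:\mathbb R^3\to T_yN$ linear, define $j$ by
$$j(x,y,\ell)\,dx=\sum_i(d\xi_i+\beta)\wedge\ell^*\omega_i(y)-d\beta\wedge\ell^*\alpha(y).$$
For $v\in H^1(B_1;K)$ set $J(v)=\int_{B_1}j(x,v,Dv)$. By (2.3 ii),
$$|j(x,y,\ell)|\le\big(\theta|\ell|^2+C|\ell|\big)\chi_{B_1}(x). \tag{5.1}$$

We call a smooth field $X(x,y)\in T_yN$, $(x,y)\in\mathbb R^3\times N$, *inward* if $X\cdot\nabla\psi\ge0$ on $\mathbb R^3\times\partial K$. For each $x$, the flow $\Xi_t(x,\cdot)$ of such a field maps $K$ into $K$ when $t\ge0$.

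**Lemma 5.1 (Invariance of $J$).** *For every $v\in H^1(B_1;K)$,*
$$J(v)=\sum_i\int_{B_1}d\xi_i\wedge v^*\omega_i. \tag{5.2}$$
*If $X$ is inward, $t\ge0$ and $v_t(x)=\Xi_t(x,v(x))$, then $J(v_t)=J(v)$.*

*Proof.* Let $\bar v(x)=(x,v(x))$. Every smooth $1$-form $\gamma$ on $\mathbb R^3\times K$ satisfies
$$d(\bar v^*\gamma)=\bar v^*d\gamma\quad\text{in }\mathcal D'(B_1). \tag{5.3}$$
To see this, extend $\gamma$ smoothly to $\mathbb R^3\times\mathbb R^L$ and mollify $v$. Both pull-backs converge in $L^1_{\rm loc}$, since they are at most quadratic in $Dv$.

By (5.3) and (2.3 i), $\sum_i\int\beta\wedge v^*\omega_i=\int d\beta\wedge v^*\alpha$. This proves (5.2).

Now regard $\omega_i$ as a closed form on $\mathbb R^3\times K$, and let $\bar\Xi_t(x,y)=(x,\Xi_t(x,y))$. Cartan's formula gives
$$\bar\Xi_t^*\omega_i-\omega_i=d\gamma_i,\qquad\gamma_i=\int_0^t\bar\Xi_\tau^*(\iota_X\omega_i)\,d\tau .$$
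By (5.3), the $L^1$ form $v_t^*\omega_i-v^*\omega_i=d(\bar v^*\gamma_i)$ is closed in the sense of distributions. Hence its wedge product with $d\xi$ has zero integral for every $\xi\in C_c^\infty(B_1)$. By mollification the same is true for $\xi=\xi_i$. ∎

Let $T_h=B(b_h,a_h)\subset Q$, $h\in\mathbb N$, be pairwise disjoint balls, the *holes*, with
$$\Lambda=\sum_ha_h<\infty .$$
On the set $\mathcal A=\{v\in y_0+H^1_0(Q;\mathbb R^L):v(x)\in K\text{ a.e.}\}$ we define
$$I(v)=\int_Q|Dv|^2-\sum_ha_h\,J\big(v(b_h+a_h\,\cdot)\big). \tag{5.4}$$
The elements of $\mathcal A$ are extended by $y_0$ outside $Q$.

**Proposition 5.2 (Existence and energy bound).** *The functional $I$ has a minimizer $u\in\mathcal A$, and*
$$\int_{\mathbb R^3}|Du|^2+|u-y_0|^2\le C\Lambda. \tag{5.5}$$

*Proof.* We have $I(v)=\int_Qf(x,v,Dv)$, where for $\ell\in\mathbb R^{L\times3}$
$$f(x,y,\ell)=|\ell|^2-\sum_ha_h^{-2}\,j\Big(\frac{x-b_h}{a_h},\,y,\,a_hP(y)\ell\Big).$$
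The function $k=\sum_ha_h^{-1}\chi_{T_h}$ satisfies $\int k^2\le C\Lambda$. As a function of $\ell$, $f$ is the sum of a quadratic form lying between $(1-\theta)|\ell|^2$ and $(1+\theta)|\ell|^2$, and of a linear form bounded by $Ck(x)|\ell|$. Hence $I$ is well defined, $f$ is convex in $\ell$, and
$$I(v)\ge\frac{1-\theta}2\int_Q|Dv|^2-C\Lambda. \tag{5.6}$$

Let $v_m\in\mathcal A$ converge to $v$ weakly in $H^1$ and a.e. Then $v\in\mathcal A$, and by convexity
$$f(x,v_m,Dv_m)\ge f(x,v_m,Dv)+f_\ell(x,v_m,Dv)\cdot(Dv_m-Dv).$$
By dominated convergence, $f(x,v_m,Dv)\to f(x,v,Dv)$ in $L^1$, and $f_\ell(x,v_m,Dv)$ converges strongly in $L^2$. Thus $I(v)\le\liminf I(v_m)$, and a minimizer $u$ exists.

Since $I(u)\le I(y_0)=0$, estimate (5.5) follows from (5.6) and Poincaré's inequality. ∎

### 5.2 The behaviour near the set $\{\psi(u)=0\}$

The next proof adapts Propositions 6.2 and 6.3 of [9]. For harmonic maps with obstacles see also [8].

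**Proposition 5.3 (The constraint exerts no force).** *Every minimizer $u$ of $I$ is weakly harmonic from $Q$ into $N$. Moreover, with $s=\psi(u)$, the function $z=Y(s)$ satisfies $-\Delta z=G$ in $\mathcal D'(Q)$, where*
$$c\,|Du|^2\chi_{\{s\le\delta_0\}}\le G\le C|Du|^2. \tag{5.7}$$

*Proof.*

**First step.** Set $F=-\sum_i\nabla^2\psi(u)(\partial_iu,\partial_iu)$. For $0<\delta\le\delta_0$ set
$$G_\delta=Z_\delta(s)F-Z_\delta'(s)|Ds|^2 .$$
Since $s\ge0$ and $Z_\delta'\le0$, (2.2) gives $G_\delta\ge c|Du|^2\chi_{\{s\le\delta\}}\geq 0$. For $\varphi\in C_c^\infty(Q)$, the chain rule gives
$$\int_QDu\cdot D\big(\varphi Z_\delta(s)\nabla\psi(u)\big)=\int_QZ_\delta(s)\,Ds\cdot D\varphi-\int_QG_\delta\,\varphi. \tag{5.8}$$

**Second step.** Let $\phi\in C_c^\infty(Q;\mathbb R^L)$. Choose $\varphi\in C_c^\infty(Q)$ such that $\varphi\min_{\partial K}|\nabla\psi|\ge|\phi|$. Then the field
$$X(x,y)=P(y)\phi(x)+\varphi(x)Z_\delta(\psi(y))\nabla\psi(y)$$
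is inward, so that $u_t=\Xi_t(x,u)$ belongs to $\mathcal A$ for $t\ge0$.

By Lemma 5.1, each term of the sum in (5.4) takes the same value at $u_t$ and at $u$. Hence $\int|Du_t|^2\ge\int|Du|^2$. Differentiating at $t=0^+$ gives $\int Du\cdot D(X(x,u))\ge0$. By (5.8) and $G_\delta\varphi\ge0$,
$$\int_QDu\cdot D\big(P(u)\phi\big)\ge-\int_QZ_\delta(s)\,Ds\cdot D\varphi .$$
As $\delta\to0$, the right-hand side tends to $-\int_{\{s=0\}}Ds\cdot D\varphi=0$. Replacing $\phi$ by $-\phi$, we obtain (3.1).

**Third step.** Since $u$ is weakly harmonic, the left-hand side of (5.8) vanishes for every $\varphi\in C_c^\infty(Q)$. Taking $\delta=\delta_0$ gives $-\Delta z=G$ with $G=G_{\delta_0}$, which satisfies (5.7). ∎

From now on $G$ is extended by zero outside $Q$.

## 6 A priori estimates near a hole

We use the following special case of Luckhaus' lemma [14].

*Let $v\in H^1(\partial B_r;K)$, with $B_r\subset\mathbb R^3$, let $y\in K$, and set*
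$$e=\int_{\partial B_r}|D_{\rm tan}v|^2+r^{-2}|v-y|^2 .$$
*There is $w\in H^1(B_r\setminus \overline B_{r/2};\mathbb R^L)$, with traces $v$ on $\partial B_r$ and $y$ on $\partial B_{r/2}$, such that*
$$\int|Dw|^2\le Cre,\qquad\operatorname{dist}(w,K)^2\le Ce\quad\text{a.e.} \tag{6.1}$$

Since $K$ is a compact smooth manifold with boundary, there is also a Lipschitz retraction $\pi_K$ of a neighbourhood of $K$ in $\mathbb R^L$ onto $K$.

**Proposition 6.1 (Lower bound for the mass of $G$ near a hole).** *There exist $\sigma\in(0,1)$, $c_1>0$, and for every $M\ge1$ a number $R_0=R_0(M)\ge1$, all independent of the holes, with the following property.*

*Let $u$ minimize $I$, let $B(b,a)$ be one of the holes, and set $v(x)=u(b+ax)$. Assume that $B(b,R_0a)$ is contained in $Q$ and meets no other hole. Assume also that for some $R\ge R_0$*
$$\int_{B_R}|Dv|^2\le M,\qquad R^{-3}\int_{B_R}|v-y_0|^2\le\sigma^2. \tag{6.2}$$
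*Then*
$$\int_{B(b,R_0a)}G\ge c_1a. \tag{6.3}$$

*Proof.* The constants $C$ below depend neither on $M$ nor on $\sigma$. Set
$$\rho_0=8M/\sigma^2,\qquad R_0=2^{1+M/\sigma^2}\rho_0 .$$

**First step: choice of a sphere.** Consider the shells $B_{2\rho}\setminus B_\rho$ with $\rho=2^i\rho_0$ and $i$ an integer, $0\le i\le M/\sigma^2$. They are disjoint and contained in $B_{R_0}$. One of them therefore satisfies
$$\int_{B_{2\rho}\setminus B_\rho}|Dv|^2\le\sigma^2 .$$

Let $\bar v$ be the mean of $v$ on $B_R$. By (6.2) and the Sobolev–Poincaré inequality, $|\bar v-y_0|\le\sigma$ and $\|v-\bar v\|_{L^6(B_R)}^2\le CM$. Hölder's inequality gives
$$\rho^{-3}\int_{B_{2\rho}}|v-y_0|^2\le C\sigma^2+CM/\rho\le C\sigma^2. \tag{6.4}$$
By Fubini's theorem there is $r\in(\rho,2\rho)$ such that $v\in H^1(\partial B_r;K)$ and
$$\int_{\partial B_r}|D_{\rm tan}v|^2\le C\sigma^2/r,\qquad r^{-2}\int_{\partial B_r}|v-y_0|^2\le C\sigma^2 .$$
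By Poincaré's inequality on the sphere, some value $y\in K$ of $v$ satisfies $r^{-2}\int_{\partial B_r}|v-y|^2\le C\sigma^2/r$. It follows that $|y-y_0|\le C\sigma$.

**Second step: comparison.** Note that $r/2>2$. We define $w$ on $B_r$ as follows:

- on $B_r\setminus B_{r/2}$, $w$ is given by (6.1), with $e\le C\sigma^2/r$;
- on $B_{r/2}\setminus B_2$, $w=y$;
- on $B_2\setminus B_1$, $w=y_0+(|x|-1)(y-y_0)$;
- on $B_1$, $w=U$.

Then $\operatorname{dist}(w,K)\le C\sigma$ and $\int_{B_r\setminus B_1}|Dw|^2\le C\sigma^2$. For $\sigma$ small, the map $\pi_K\circ w$ is well defined. It equals $U$ in $B_1$ and $v$ on $\partial B_r$.

No other hole meets $B(b,ra)$. The minimality of $u$, together with (5.2) and (2.3 iii), thus gives for $\sigma$ small
$$\int_{B_r}|Dv|^2-J(v)\le-c_0+C\sigma^2\le-c_0/2. \tag{6.5}$$

**Third step: energy near $\partial K$.** Set
$$g=\int_{B_{2\rho}\cap\{\psi(v)\le\delta_0\}}|Dv|^2 .$$
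By (5.1) and $\theta<1$, we have $j(x,y,\ell)-|\ell|^2\le C\min\{1,|\ell|\}$. Hence (6.5) implies
$$c_0/2\le C\,|B_1\cap\{\psi(v)>\delta_0\}|+Cg^{1/2}. \tag{6.6}$$

The function $\zeta=\min\{\psi(v),\delta_0\}$ satisfies $\int_{B_{2\rho}}|D\zeta|^2\le Cg$. By (6.4) and $\psi(y_0)=0$, its mean on $B_{2\rho}$ is at most $C\sigma$. We now fix $\sigma$ so small that the second step applies and this mean is at most $\delta_0/2$. The Sobolev–Poincaré inequality then gives
$$\frac{\delta_0}2\,|B_{2\rho}\cap\{\psi(v)>\delta_0\}|^{1/6}\le Cg^{1/2}.$$
So (6.6) yields $c_0/2\le C(g^3+g^{1/2})$, that is $g\ge c$. Returning to the original variables and using (5.7), we obtain (6.3). ∎

The second estimate converts this mass into a lower bound for the Hessian. It only uses (3.2).

**Proposition 6.2 (Lower bound for the Hessian on a shell).** *There are absolute constants $\tau_0>0$ and $c_2>0$ with the following property. Let $G\in L^1(\mathbb R^3)$ be nonnegative with compact support, let $b\in\mathbb R^3$ and $r>0$, and set*
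$$\mu=\int_{B(b,r)}G,\qquad W(r)=\int_{\mathbb R^3}G(x)\min\Big\{\frac{|x-b|}r,\frac{r^4}{|x-b|^4}\Big\}\,dx .$$
*If $\mu>0$ and $W(r)\le\tau_0\mu$, then*
$$\big|\{x:\ r/2<|x-b|<r,\ |\mathcal TG(x)|\ge c_2\mu r^{-3}\}\big|\ge c_2r^3. \tag{6.7}$$

*Proof.* By translation and scaling we may assume $b=0$, $r=1$ and $\mu=1$. Let $\mathcal S=\{1/2<|x|<1\}$.

The kernel $D^2\Gamma$ is continuous and not constant on $\mathcal S$. So for some $c_2>0$ there are two balls in $\mathcal S$, each of measure at least $2c_2$, whose images under $D^2\Gamma$ are at distance at least $4c_2$. For every constant matrix $H$, we then have $|D^2\Gamma+H|\ge2c_2$ on the whole of one of these balls.

Write $G=G_1+G_2+G_3$, the three terms being the restrictions of $G$ to $\{|x|<1/4\}$, $\{1/4\le|x|\le2\}$ and $\{|x|>2\}$. The hypothesis gives
$$\int|x|G_1\le\tau_0,\qquad\Big|1-\int G_1\Big|\le4\tau_0,\qquad\int G_2\le16\tau_0,\qquad\int|x|^{-4}G_3\le\tau_0 .$$
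Since $|D^3\Gamma(x)|\le C|x|^{-4}$, on $\mathcal S$ we have, with $H=(D^2\Gamma*G_3)(0)$,
$$|\mathcal TG_1-D^2\Gamma|\le C\tau_0,\qquad|\mathcal TG_3-H|\le C\tau_0 .$$
By (3.2), $|\mathcal TG_2|\le\sqrt{\tau_0}$ outside a set of measure at most $C\sqrt{\tau_0}$.

For $\tau_0$ small we conclude that $|\mathcal TG-D^2\Gamma-H|\le c_2$ on $\mathcal S$, except on a set of measure at most $c_2$. This proves (6.7). ∎

## 7 Proofs of the summability Theorem 4.1 and of Corollary 4.2

**Proof of Theorem 4.1 i).** Let $V\Subset\Omega$. Since $\Delta u\in L^1(\Omega)$, (3.2) gives $|V\cap\{|D^2u|>t\}|\le C(u,V)/t$. Therefore
$$\int_V\Phi(|D^2u|)\le\Phi(1)|V|+C(u,V)\sum_{i\ge0}2^{-i}\Phi(2^{i+1})<\infty. \qquad∎$$

**Proof of Theorem 4.1 ii).**

**First step: reductions.** A dilation of $\Omega$ replaces $\Phi(t)$ by a function $\Phi(ct)$, which preserves (4.1). We may thus assume $\Omega\subset(0,1)^n$. It is then enough to treat $n=3$ and $\Omega=Q$. Indeed, one extends $u$ independently of $x_4,\dots,x_n$, replaces $S$ by $S\times\mathbb R^{n-3}$, and restricts both to $\Omega$.

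We may also assume
$$\Phi(t)\le t, \tag{7.1}$$
because $\min\{\Phi(t),t\}$ still satisfies (4.1). This is clear if $\Phi(t)\le t$ for all large $t$. Otherwise $\Phi(t_m)>t_m$ along a sequence $t_m\to\infty$, and $\int_{t_m}^\infty\min\{\Phi(t),t\}t^{-2}dt\ge1$ for every $m$.

For any family of holes, let $u$, $z$ and $G$ be as in Section 5. The function $h=z-\Gamma*G$ is harmonic in $Q$. The chain rule for approximate derivatives gives $|D^2z|\le C(|D^2u|+|Du|^2)$. Hence there is $C_*$, independent of the holes, such that
$$|\mathcal TG|\le C_*\max\{|D^2u|,|Du|^2,|D^2h|\}\quad\text{a.e. in }Q .$$
By (7.1),
$$\Phi(|\mathcal TG|/C_*)\le\Phi(|D^2u|)+|Du|^2+|D^2h|. \tag{7.2}$$
The last two terms are locally integrable. It is therefore enough to prove that the left-hand side of (7.2) is not integrable on any small ball centred on $S$. We set $c_3=c_1c_2/C_*$.

**Second step: choice of the holes.** Let $\lambda$ be a negative integer power of $2$, to be chosen small. Set $\lambda_m=2^{-m}\lambda$ for $m\ge0$, and $\varepsilon_0=1$. By (4.1), for every $m\ge1$ there is an integer $i_m\ge1$ such that
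$$\sum_{i=1}^{i_m}8^{-i}\,\Phi(c_3\lambda_m8^i)\ge m. \tag{7.3}$$
Put $R_m=R_0(1/\lambda_m)$. Choose inductively negative integer powers $\varepsilon_m$ of $2$ such that
$$\varepsilon_m\le\lambda_{m-1}\varepsilon_{m-1}/2,\qquad R_m\varepsilon_m^2\le2^{-i_m}. \tag{7.4}$$

Let $Q_0=Q$. Suppose that $Q_{m-1}$ is, up to a null set, a union of dyadic cubes of side $\varepsilon_m$. We call these cubes the *cells of generation $m$*. At the centre $b$ of each of them we place the hole $B(b,a_m)$, where
$$a_m=\lambda_m\varepsilon_m^3 .$$
We obtain $Q_m$ from $Q_{m-1}$ by removing from each cell the concentric open cube of side $\lambda_m\varepsilon_m$. By the first inequality in (7.4), the construction can be continued.

The removed cubes of all generations are pairwise disjoint. By (7.4),
$$R_ma_m\le2^{-i_m}\lambda_m\varepsilon_m. \tag{7.5}$$
So $B(b,R_ma_m)$ lies in the removed cube centred at $b$, and it meets no other hole.

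There are at most $\varepsilon_m^{-3}$ cells of generation $m$. With $Q_\infty=\bigcap_mQ_m$, it follows that
$$\Lambda\le\sum_{m\ge1}\lambda_m=\lambda,\qquad|Q\setminus Q_\infty|\le\sum_{m\ge1}\lambda_m^3\le\lambda .$$
Let $u$ be a minimizer of $I$ for the family of all these holes. By Propositions 5.2 and 5.3, $u$ is weakly harmonic, and $e=|Du|^2+|u-y_0|^2$ satisfies $\int e\le C\lambda$.

**Third step: the good cells.** Let
$$E=\Big\{x\in Q_\infty:\ \int_{B(x,\rho)}e\le\frac{\sigma^2}8\rho^3\ \text{ for all }\rho>0\Big\}.$$
The Hardy–Littlewood maximal inequality gives $|Q\setminus E|\le C\lambda$.

Let $S$ be the set of points of $Q$ all of whose neighbourhoods meet $E$ in a set of positive measure. Then $S$ is relatively closed and $|E\setminus S|=0$. For $\lambda$ small we thus have $\int_Q|Du|^2\le\eta$ and $|Q\setminus S|\le\eta$.

We call a cell *good* if it meets $E$. Let $q$ be a good cell of generation $m$, with centre $b$, and write $\varepsilon=\varepsilon_m$, $a=a_m$. If $x\in q\cap E$ and $\rho\ge\varepsilon$, then $B(b,\rho)\subset B(x,2\rho)$. Hence
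$$\int_{B(b,\rho)}e\le\sigma^2\rho^3\qquad\forall\rho\ge\varepsilon. \tag{7.6}$$
Taking $\rho=\varepsilon$ shows that (6.2) holds with $M=1/\lambda_m$ and $R=\varepsilon/a$. Moreover $R\ge R_m$ by (7.5).

Set $r_i=2^{-i}\varepsilon$. Proposition 6.1, inequality (7.5) and the sign of $G$ give
$$\int_{B(b,r_i)}G\ge c_1a\qquad\text{for }1\le i\le i_m. \tag{7.7}$$

**Fourth step: summation over the shells.** For every $d>0$,
$$\sum_{i\ge1}\min\{d/r_i,\ r_i^4/d^4\}\le C\min\{1,\ \varepsilon^4/d^4\}.$$
Using $G\le Ce$ and (7.6), we obtain
$$\sum_{i\ge1}W(r_i)\le C\sum_{l\ge0}2^{-4l}\int_{B(b,2^l\varepsilon)}e\le C\varepsilon^3=Ca/\lambda_m .$$
Thus $W(r_i)\le\tau_0c_1a$ for all indices $i$, with at most $C/\lambda_m$ exceptions.

If $i\le i_m$ is not an exception, Proposition 6.2 applies by (7.7). Since $a/r_i^3=\lambda_m8^i$, it gives
$$\int_{B(b,r_i)\setminus B(b,r_{i+1})}\Phi(|\mathcal TG|/C_*)\ge c_2\,\varepsilon^3\,8^{-i}\,\Phi(c_3\lambda_m8^i).$$
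These shells are disjoint and contained in $q$. By (7.1), each term of the sum in (7.3) is at most $c_3\lambda_m$. The exceptional indices therefore contribute at most $C$ to that sum. We have proved that every good cell $q$ of generation $m$ satisfies
$$\int_q\Phi(|\mathcal TG|/C_*)\ge c_2(m-C)\,|q|. \tag{7.8}$$

**Fifth step: conclusion.** Let $x\in S$ and $B(x,2\rho)\Subset Q$. The cells of generation $m$ which meet $E\cap B(x,\rho)$ are good, and they cover this set up to a null set. For large $m$ they are contained in $B(x,2\rho)$. By (7.8),
$$\int_{B(x,2\rho)}\Phi(|\mathcal TG|/C_*)\ge c_2(m-C)\,|E\cap B(x,\rho)| .$$
Since $|E\cap B(x,\rho)|>0$ and $m$ is arbitrarily large, the integral is infinite. In view of (7.2), this proves (4.2). ∎

**Proof of Corollary 4.2.** Assertion i) follows from (4.2) and the observation after Definition 3.2.

Second order Riesz transforms map $\mathcal H^1$ into $L^1$. Hence $\Delta u\in\mathcal H^1_{\rm loc}(V)$ would imply $u\in W^{2,1}_{\rm loc}(V)$. This proves ii).

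Suppose that $\mathsf A$ is as in iii), and set $\mathsf V=\mathsf A\,Du\in L^2(V)$. Then
$$\operatorname{div}\mathsf V=(D\mathsf A-\mathsf A\Theta)\cdot Du,\qquad\partial_i\mathsf V_l-\partial_l\mathsf V_i=\partial_i\mathsf A\,\partial_lu-\partial_l\mathsf A\,\partial_iu .$$
The right-hand sides are sums of products of a divergence free $L^2$ field and an $L^2$ gradient. By [7] they belong to $\mathcal H^1_{\rm loc}(V)$.

Since $\Delta\mathsf V_l=\partial_l\operatorname{div}\mathsf V+\sum_i\partial_i(\partial_i\mathsf V_l-\partial_l\mathsf V_i)$, the same property of the Riesz transforms gives $\mathsf V\in W^{1,1}_{\rm loc}(V)$. As $\mathsf A^{-1}\in H^1\cap L^\infty$ and $\mathsf V\in L^2$, we get $Du=\mathsf A^{-1}\mathsf V\in W^{1,1}_{\rm loc}(V)$. This contradicts i). ∎

## 8 Proof of Theorem 4.3 on the targets

Let $p_1,p_2,p_3$ be the vertices, in counterclockwise order, of an equilateral triangle inscribed in the unit circle of the plane $\{x_3=0\}\subset\mathbb R^3$. Indices are taken modulo $3$. The sides have length $\sqrt3$ and unit tangents $t_i=(p_{i+1}-p_i)/\sqrt3$.

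**First step: the functions $\xi_i$ and the form $\beta$.** We construct compactly supported $\xi_i$ (Lipschitz) and $\beta$ (smooth), and numbers $\theta<1<\nu$, such that
$$|d\xi_i+\beta|\le\theta\ \text{ a.e.},\qquad\xi_i(p_{i+1})-\xi_i(p_i)=\nu\sqrt3. \tag{8.1}$$

Let $\zeta_i(x)=\frac12(|x-p_i|-|x-p_{i+1}|)$. This function is bounded, and $\zeta_i(p_{i+1})-\zeta_i(p_i)=\sqrt3$. Its gradient
$$D\zeta_i=\frac12\Big(\frac{x-p_i}{|x-p_i|}-\frac{x-p_{i+1}}{|x-p_{i+1}|}\Big)$$
has norm at most $1$ and tends to $0$ at infinity. Choose a slowly varying $\chi\in C_c^\infty(\mathbb R^3)$, equal to $1$ on a large ball, so that $|D(\chi\zeta_i)|\le1/2$ outside that ball. Set $T(x)=\chi(x)(-x_2,x_1,0)$. On the side $[p_i,p_{i+1}]$ we have $T\cdot t_i=1/2$.

Let $\mathcal G_i$ be the closure of the set of pairs $(x,D(\chi\zeta_i)(x))$ with $x\in\operatorname{supp}\chi\setminus\{p_i,p_{i+1}\}$. This set is compact, and $|q|\le1$ for $(x,q)\in\mathcal G_i$.

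Suppose that $(x,q)\in\mathcal G_i$ and $|q|=1$. Along an approximating sequence, the two unit vectors in the formula for $D\zeta_i$ must tend to $q$ and $-q$. Thus $x-p_i=|x-p_i|q$ and $p_{i+1}-x=|p_{i+1}-x|q$. It follows that $x\in[p_i,p_{i+1}]$, $q=t_i$ and $q\cdot T(x)=1/2$.

By compactness, $|q|\le1-c$ on the part of $\mathcal G_i$ where $q\cdot T(x)\le1/4$. On the remaining part, $|q-\epsilon T(x)|^2\le1-\epsilon/2+C\epsilon^2$. For a small $\epsilon>0$ we therefore have
$$\theta_0:=\max_i\|D(\chi\zeta_i)-\epsilon T\|_{L^\infty}<1 .$$
Fix $\nu\in(1,1/\theta_0)$. Then $\xi_i=\nu\chi\zeta_i$, $\beta=-\nu\epsilon\,T\cdot dx$ and $\theta=\nu\theta_0$ satisfy (8.1).

**Second step: three dipoles.** Let $\mathbb M=S^2\times S^2\times S^2$, with the product metric $g_{\mathbb M}$. Let $\varpi_i$ be twice the area form of the $i$-th factor. For a linear map $\ell=(\ell_1,\ell_2,\ell_3)$ from $\mathbb R^3$ into a tangent space of $\mathbb M$, we have $|\ell^*\varpi_i|\le|\ell_i|^2$. Hence by (8.1)
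$$\Big|\sum_i(d\xi_i+\beta)\wedge\ell^*\varpi_i\Big|\le\theta|\ell|^2. \tag{8.2}$$

We now recall the construction of [4]. The inverse stereographic projection has energy $8\pi$. Modifying it near infinity and rescaling, we get a smooth map $w_0:\mathbb R^2\to S^2$ of degree one, equal to a point $o$ outside the unit disc, with $\int|Dw_0|^2<8\pi\nu$.

Let $\varrho$ be smooth on $[0,\sqrt3]$, positive in the interior, equal to $t$ near $0$ and to $\sqrt3-t$ near $\sqrt3$. For a small $\tau>0$ set
$$w_i(p_i+t\,t_i+x')=w_0\Big(\frac{x'}{\tau\varrho(t)}\Big),\qquad0<t<\sqrt3,\quad x'\perp t_i,$$
and $w_i=o$ elsewhere. The map $w_i$ is smooth except at $p_i$ and $p_{i+1}$, and it is homogeneous of degree zero around each of these points. Since $|\partial_tw_i|\le\tau|\varrho'||D_{x'}w_i|$, its energy is less than $8\pi\nu\sqrt3$ for $\tau$ small.

The degrees of $w_i$ at its two singular points are $\pm1$ and have opposite signs. After a reflection of $x'$ if necessary, the degree is $+1$ at $p_i$ and $-1$ at $p_{i+1}$.

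Let $w=(w_1,w_2,w_3)$. Stokes' formula outside small balls centred at the vertices gives
$$\int d\xi_i\wedge w^*\varpi_i=8\pi\big(\xi_i(p_{i+1})-\xi_i(p_i)\big)=8\pi\nu\sqrt3 .$$
Consequently
$$\int_{\mathbb R^3}|Dw|^2<\sum_i\int_{\mathbb R^3}d\xi_i\wedge w^*\varpi_i. \tag{8.3}$$
Inequalities (8.2) and (8.3) are (2.3 ii) and (2.3 iii) on $\mathbb M$. However $\sum_i\varpi_i$ is not exact, so we must change the target.

**Third step: a three-dimensional model.** Let $\Sigma=\mathbb R^3\cup\{\infty\}$, with a round metric $g_\Sigma$, and let $\Sigma'=\Sigma\setminus\{p_1,p_2,p_3\}$. The map $w$ is smooth on $\Sigma'$. We set $\omega_i=w^*\varpi_i$.

At each vertex the degrees of $w_1,w_2,w_3$ add up to zero. So the closed form $\sum_i\omega_i$ has zero integral on small spheres around the vertices. These spheres generate $H_2(\Sigma')$, and therefore $\sum_i\omega_i=d\alpha$ on $\Sigma'$.

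Choose a small $\rho>0$ such that $w$ is homogeneous of degree zero in each ball $B(p_i,2\rho)$. Set
$$K_0=\Sigma\setminus\bigcup_iB(p_i,\rho),\qquad y_0=(1+\rho)p_1\in\partial K_0 .$$
Define $U_0:\mathbb R^3\to K_0$ by
$$U_0(x)=\begin{cases}p_i+\rho\,(x-p_i)/|x-p_i|&\text{in }B(p_i,\rho),\\ x&\text{in the rest of }B_2,\\ x/(3-|x|)&\text{if }2\le|x|\le3,\\ y_0/(|x|-3)&\text{if }3\le|x|\le4,\\ y_0&\text{if }|x|\ge4.\end{cases}$$
This map has finite energy for $g_\Sigma$. Moreover $w\circ U_0=w$. Indeed $w$ is homogeneous near the vertices, and it equals $(o,o,o)$ both outside $B_2$ and on the ray $\{tp_1:t>1\}$.

On $\Sigma'$ consider the metric $g_0=w^*g_{\mathbb M}+\epsilon^2g_\Sigma$. Then (2.3 ii) follows from (8.2). The energy of $U_0$ for $g_0$ is $\int|Dw|^2+O(\epsilon^2)$, so (2.3 iii) follows from (8.3) for $\epsilon$ small. By Remark 2.1, the pair $(K_0,y_0)$ satisfies (2.3).

We fix $\psi_0\in C^\infty(\Sigma)$, having $0$ as a regular value, such that $K_0=\{\psi_0\ge0\}$.

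**Fourth step: proof of i).** Let $k=\dim N\ge3$. In the Riemannian product $\Sigma'\times\mathbb R^{k-3}$ set
$$\psi(y,y')=\psi_0(y)-|y'|^2,\qquad K=\{\psi\ge0\}.$$
The set $K$ is compact, $0$ is a regular value of $\psi$, and $(y_0,0)\in\partial K$. Assumption (2.3) holds with $U=(U_0,0)$ and with the forms pulled back from $\Sigma'$.

The product $\Sigma'\times\mathbb R^{k-3}$ is diffeomorphic to an open subset of $\mathbb R^k$, hence to an open subset of $N$. We extend the metric from a neighbourhood of $K$ to a metric $g$ on $N$. We extend $\psi$ from a neighbourhood of $K$ by negative values.

Let $f=-\mu^{-1}\arctan(\mu^2\psi)$. The metrics $e^{2f}g$ tend uniformly to $g$ as $\mu\to\infty$, so they satisfy (2.3) for large $\mu$. On $\partial K$ we have $f=0$ and $df=-\mu\,d\psi$. Hence, on the tangent spaces of $\partial K$, the Hessian of $\psi$ for $e^{2f}g$ equals
$$\nabla^2\psi-\mu|\nabla\psi|^2g .$$
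This form is negative definite for large $\mu$. Remark 2.2 then gives (2.1), and Remark 2.1 gives the openness.

**Fifth step: proof of ii).** Extend $g_0$ from a neighbourhood of $K_0$ to a metric on $\Sigma$. The Nash–Kuiper theorem [11] states that a closed Riemannian manifold which embeds smoothly in $\mathbb R^k$ with positive codimension has a $C^1$ isometric embedding there.

We apply it to $\Sigma$, approximate the embedding in $C^1$ by a smooth one, shrink it, and send it into the unit sphere $S^k$ by normal coordinates. This realizes $\Sigma$ as a smooth submanifold of $S^k$ whose induced metric is, up to a constant factor, as close to $g_0$ in $C^0$ as we wish. By Remark 2.1, $(K_0,y_0)$ satisfies (2.3) for the induced metric.

Let $\pi$ be the nearest point projection from a tubular neighbourhood onto $\Sigma$. In that neighbourhood set
$$D=\{y:\ \operatorname{dist}(y,\Sigma)^2\le\epsilon\,\psi_0(\pi(y))\}.$$
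For $\epsilon$ small, $D$ is a compact domain of $S^k$ with smooth boundary, $K_0\subset D$ and $y_0\in\partial D$. The operator norm of $d\pi$ on $D$ tends to $1$ as $\epsilon\to0$. Pulling the forms back by $\pi$, we see that $(D,y_0)$ satisfies (2.3) for some $\epsilon>0$.

Next fix a smooth embedded curve $\mathcal C$ in the $(t,h)$ plane, along which both coordinates are nondecreasing. We require that it coincide with $\{h=0\}$ for $t\le1/2$, with $\{t=1\}$ for $1\le h\le3$, and with $\{h=4\}$ for $t\ge2$. For small $\tau>0$,
$$N=\big\{(1+\tau h)\,y:\ y\in S^k,\ (\operatorname{dist}(y,D)/\tau,\,h)\in\mathcal C\big\}$$
is a smooth closed hypersurface. It contains $D$ and lies within distance $4\tau$ of $S^k$.

Let $\psi(y)=(1+2\tau)^2-|y|^2$ on $N$. Near $\{\psi=0\}$ the hypersurface is a piece of a cone with vertex at the origin, so the position vector is tangent to $N$. There $\nabla\psi=-2y\neq 0$, and $\nabla^2\psi$ is $-2$ times the metric.

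The map $y\mapsto y/|y|$ does not increase lengths on $N$ and is the identity on $D$. It sends $K=\{\psi\ge0\}$ into the $\tau$-neighbourhood of $D$. Pulling the forms back by this map gives (2.3 i), and for $\tau$ small it gives (2.3 ii) with a slightly larger $\theta<1$.

Finally, $y_0$ is joined in $K$ to a point of $\partial K$ by a path of length $O(\tau)$. We let $U$ run along this path as $|x|$ goes from $1$ to $2$. This adds $O(\tau^2)$ to the energy and does not change the other integral in (2.3 iii). For $\tau$ small, (2.1) and (2.3) hold with the end of the path as base point.

**Sixth step: proof of iii).** Let $X$ be the quotient of $S^3\times S^3\times S^3\subset(\mathbb C^2)^3$ by the torus
$$\{(e^{i\vartheta_1},e^{i\vartheta_2},e^{i\vartheta_3}):\ \vartheta_1+\vartheta_2+\vartheta_3=0\}.$$
The three Hopf maps define a circle bundle $\mathrm{pr}:X\to\mathbb M$. The sum of the three standard contact forms descends to a connection form on this bundle. A nonzero constant multiple $\alpha$ of it satisfies $d\alpha=\sum_i\mathrm{pr}^*\varpi_i$. For $\epsilon>0$, the metric
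$$g_X=\mathrm{pr}^*g_{\mathbb M}+\epsilon^2\,\alpha\otimes\alpha$$
is invariant under the transitive action of $SU(2)^3$.

By the third step, the pull-back of the bundle by $w:\Sigma'\to\mathbb M$ has vanishing real Euler class. Since $H^2(\Sigma';\mathbb Z)=\mathbb Z^2$ has no torsion, this pull-back is trivial. So $w$ has a smooth lift $\tilde w:\Sigma'\to X$.

The map $U_1=\tilde w\circ U_0$ is constant outside $B_4$ and satisfies $\mathrm{pr}\circ U_1=w$. Its energy is $\int|Dw|^2+O(\epsilon^2)$. We fix $\epsilon$ so small that this energy is less than the right-hand side of (8.3).

On $N=S^1\times X$ take $\psi=\cos\vartheta$, $U=(\pi/2,U_1)$ and $\omega_i=\mathrm{pr}^*\varpi_i$. By (8.2) and the choice of $\epsilon$, assumption (2.3) holds for $\kappa=0$. By Remark 2.1 it holds for all small $\kappa$.

On the tangent spaces of $\{\psi=0\}=\{\vartheta=\pm\pi/2\}$, the Hessian of $\psi$ equals
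$$\tfrac12(1-\kappa\cos\vartheta)'\,(\cos\vartheta)'\,g_X=-\tfrac\kappa2\,g_X .$$
For $\kappa>0$, Remark 2.2 gives (2.1). Theorem 4.3 is proved. ∎

## References

[1] L. Ambrosio, A. C. Ponce, R. Rodiac, Critical weak-$L^p$ differentiability of singular integrals, *Rev. Mat. Iberoam.* 36 (2020).

[2] C. Bellettini, G. Tian, Compactness results for triholomorphic maps, *J. Eur. Math. Soc.* 21 (2019).

[3] F. Bethuel, H. Brezis, J.-M. Coron, Relaxed energies for harmonic maps, in *Variational Methods (Paris, 1988)*, Birkhäuser, 1990.

[4] H. Brezis, J.-M. Coron, E. H. Lieb, Harmonic maps with defects, *Comm. Math. Phys.* 107 (1986).

[5] A. P. Calderón, A. Zygmund, On the existence of certain singular integrals, *Acta Math.* 88 (1952).

[6] D. Cioranescu, F. Murat, Un terme étrange venu d'ailleurs, in *Nonlinear Partial Differential Equations and Their Applications, Collège de France Seminar*, Vols. II and III, Pitman, 1982.

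[7] R. Coifman, P.-L. Lions, Y. Meyer, S. Semmes, Compensated compactness and Hardy spaces, *J. Math. Pures Appl.* 72 (1993).

[8] F. Duzaar, Variational inequalities and harmonic mappings, *J. Reine Angew. Math.* 374 (1987).

[9] D. Giachetti, P. J. Martínez-Aparicio, F. Murat, A semilinear elliptic equation with a mild singularity at $u=0$: existence and homogenization, *J. Math. Pures Appl.* 107 (2017).

[10] F. Hélein, *Harmonic Maps, Conservation Laws and Moving Frames*, 2nd ed., Cambridge University Press, 2002.

[11] N. H. Kuiper, On $C^1$-isometric imbeddings I, II, *Indag. Math.* 17 (1955); J. Nash, $C^1$ isometric imbeddings, *Ann. of Math.* 60 (1954).

[12] T. Lamm, B. Sharp, Global estimates and energy identities for elliptic systems with antisymmetric potentials, *Comm. Partial Differential Equations* 41 (2016).

[13] F.-H. Lin, T. Rivière, Energy quantization for harmonic maps, *Duke Math. J.* 111 (2002).

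[14] S. Luckhaus, Partial Hölder continuity for minima of certain energies among maps into a Riemannian manifold, *Indiana Univ. Math. J.* 37 (1988); see also L. Simon, *Theorems on Regularity and Singularity of Energy Minimizing Maps*, Birkhäuser, 1996, Section 2.6.

[15] T. Rivière, Everywhere discontinuous harmonic maps into spheres, *Acta Math.* 175 (1995).

[16] T. Rivière, Conservation laws for conformally invariant variational problems, *Invent. Math.* 168 (2007); arXiv:math/0603380.

[17] D. Ziener, Nonconstant weakly harmonic maps with constant trace, arXiv:2609.14760 (2026).
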